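\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\EnK}{E_{\mathrm{nK}}}
\newcommand{\Eas}{E_{\mathrm{nK}}^{\mathrm{as}}}
\newcommand{\Ean}{E_{\mathrm{nK}}^{\mathrm{an}}}
\newcommand{\HBC}{H^{1,1}_{\mathrm{BC}}(X,\mathbb R)}
\newcommand{\HBCt}{\widetilde H^{1,1}_{\mathrm{BC}}(X,\mathbb R)}
\newcommand{\ddc}{dd^c}
\newcommand{\A}{\mathcal A}
\newcommand{\Oh}{\mathcal O}
\newcommand{\uu}{\mathfrak u}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\Sing}{Sing}
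\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\NNef}{NNef}
\DeclareMathOperator{\osc}{osc}

\title{Non--K\"ahler loci of big classes on compact complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first show that a big and nef class on an arbitrary reduced compact complex space contains a K\"ahler current with analytic singularities exactly along its null locus. This yields the Demailly--P\u{a}un theorem for all spaces in Fujiki's class. We then drop nefness. On a locally irreducible space whose singular locus has dimension at most one, the non--K\"ahler locus of every big class is the polar set of a K\"ahler current with analytic singularities; this fails without local irreducibility. As a consequence, the Boucksom--Broustet--Pacienza conjecture holds for all normal complex projective threefolds.
\end{abstract}

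\section{Introduction}

This paper is about the set where a big cohomology class on a singular space fails to be K\"ahler. On a compact K\"ahler manifold, Demailly--P\u{a}un \cite{DP04} proved that a nef class with positive volume on every subvariety is K\"ahler. Collins--Tosatti \cite{CT15} refined this by identifying the non--K\"ahler locus of a big and nef class with its null locus.

Both theorems have singular versions. The first was extended to subvarieties of K\"ahler manifolds in \cite{CT16} and to normal spaces in \cite{DHP24}; see also \cite{Dan24}. For the second, Hacon--P\u{a}un \cite[Theorem~4.21]{HP24} identified the null locus with a restricted non--K\"ahler locus on normal K\"ahler spaces, and Hacon--Li--Xie \cite[Theorem~4.2]{HLX26} did so on normal spaces in Fujiki's class $\mathcal C$. Recently, Vu proved the Demailly--P\u{a}un theorem on all compact weakly K\"ahler spaces \cite[Theorem~1.1]{Vu26}. He also showed that the restricted and the usual non--K\"ahler loci agree for big and nef classes on normal K\"ahler spaces \cite[Theorem~1.4]{Vu26}. Our first goal is a single statement containing these two results, with no normality or K\"ahler hypothesis. Our second goal is to go beyond nef classes.

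Let $X$ be a reduced compact complex space, possibly reducible and not of pure dimension. As in \cite{Vu26}, $\HBCt$ is the space of smooth closed real $(1,1)$-forms modulo $\ddc C^\infty(X,\mathbb R)$, and $\HBC$ is the subspace given by forms with smooth local potentials. A \emph{weakly K\"ahler} form is a closed form which locally extends to a positive definite ambient form. It is \emph{K\"ahler} if the extension can be taken closed. A big class $\alpha$ has three non--K\"ahler loci
\begin{equation}\label{eq:three}
\EnK(\alpha)\subset\Eas(\alpha)\subset\Ean(\alpha).
\end{equation}
Each is an intersection of the positive Lelong loci of K\"ahler currents in $\alpha$. The first uses all such currents. The second uses those with weak analytic singularities in the sense of \cite{HP24}, which is a condition on a modification of $X$. The third uses those whose singularities are given by a coherent ideal on $X$ itself (Definition~\ref{def:A}). If $\alpha$ is nef, $\Null(\alpha)$ is the union of the positive-dimensional irreducible analytic sets $V$ with $\int_V\alpha^{\dim V}=0$. Our first main result is the following.

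\begin{theorem}\label{thm:nef}
Let $X$ be a reduced compact complex space and let $\alpha\in\HBCt$ be big and nef. Then
\[
\EnK(\alpha)=\Eas(\alpha)=\Ean(\alpha)=\Null(\alpha).
\]
Moreover, $\alpha$ contains a K\"ahler current with analytic singularities whose polar set is $\Null(\alpha)$ and which is a weakly K\"ahler form on $X\setminus\Null(\alpha)$. If $\alpha\in\HBC$, this form can be chosen K\"ahler.
\end{theorem}

Let $\widetilde{\mathcal K}\subset\HBCt$ and $\mathcal K\subset\HBC$ be the weakly K\"ahler and K\"ahler cones. Let $\widetilde{\mathcal P}$ and $\mathcal P$ be the sets of classes in these two spaces with positive top self-intersection on every positive-dimensional irreducible analytic set. The case of an empty null locus gives a K\"ahlerness criterion.

\begin{corollary}\label{cor:DP}
Let $X$ be a reduced compact complex space in class $\mathcal C$. Then $\widetilde{\mathcal K}$ is the set of nef classes in $\widetilde{\mathcal P}$, and $\mathcal K$ is the set of nef classes in $\mathcal P$. In particular, each of $\widetilde{\mathcal K}$, $\mathcal K$ is either empty or a connected component of $\widetilde{\mathcal P}$, $\mathcal P$ respectively.
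\end{corollary}

Weakly K\"ahler spaces are in class $\mathcal C$, so this contains \cite[Theorem~1.1]{Vu26}. Whether class $\mathcal C$ follows from the other hypotheses is a question in the range of \cite[Conjecture~0.8]{DP04}, which we do not address. The proof of Theorem~\ref{thm:nef} follows the gluing strategy of \cite{CT15,HP24}, and the inclusion $\Null(\alpha)\subset\EnK(\alpha)$ is obtained by Vu's argument.

Now let $\alpha$ be big but not necessarily nef. On a manifold the three loci \eqref{eq:three} coincide, by Demailly's regularization \cite{Dem92,Bou04}. On a singular space, regularizing on a resolution creates poles along $\Sing X$, and there are no smooth nef potentials with which to remove them. The loci can indeed differ: Example~\ref{ex} gives a big line bundle on a projective surface with two components for which $\EnK\neq\Eas$. Here is our second main result.

\begin{theorem}\label{thm:big}
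Let $X$ be a locally irreducible (for instance, normal) compact complex space and let $\alpha\in\HBCt$ be big. Let $Z$ be an irreducible component of the analytic set $\Ean(\alpha)$. Then $Z\subset\EnK(\alpha)$, unless possibly $Z$ has positive dimension and is strictly contained in an irreducible component of $\Sing X$. In particular, if $\dim\Sing X\le1$, then
\[
\EnK(\alpha)=\Eas(\alpha)=\Ean(\alpha).
\]
\end{theorem}

Thus on a normal space the three loci agree outside an analytic set of codimension at least three, and on a normal threefold they agree everywhere. Nothing is assumed about the type of the singularities.

There is an algebraic counterpart. For a pseudoeffective $\mathbb R$-Cartier divisor $D$ on a normal projective variety, Boucksom--Broustet--Pacienza \cite[Conjecture~2.7]{BBP13} conjectured that the non-nef locus $\NNef(D)$ equals the restricted base locus $\mathbf B_-(D)$. Cacciola--Di~Biagio \cite{CD13} proved this away from the non-klt locus, and hence when that locus is finite, in particular for surfaces. See \cite{Iwa26} for recent work. To our knowledge the case of threefolds was open.

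\begin{corollary}\label{cor:BBP}
Let $D$ be a pseudoeffective $\mathbb R$-Cartier divisor on a normal complex projective variety $X$. Then $\mathbf B_-(D)\setminus\NNef(D)$ is contained in a countable union of subvarieties of dimension less than $\dim\Sing X$. If $\dim\Sing X\le1$, in particular if $\dim X=3$, then $\mathbf B_-(D)=\NNef(D)$.
\end{corollary}

One would like the equality in Theorem~\ref{thm:big} on every normal space, which would give the whole conjecture over $\mathbb C$. We have not proved this. Our argument does not reach positive-dimensional subvarieties lying strictly inside a component of $\Sing X$.

The proof of Theorem~\ref{thm:big} combines Kiselman's attenuation of singularities \cite{Kis79,Dem94}, an inequality in the spirit of Izumi \cite{Izu85} on the fibers of a resolution, and a lemma of Darvas--Di~Nezza--Lu \cite{DDL21}. Local irreducibility enters only through the connectedness of these fibers, which also underlies Wu's proof of the non-archimedean envelope property \cite{Wu26}.

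Section~\ref{sec:prelim} collects facts on currents with analytic singularities. Theorem~\ref{thm:nef} and Corollary~\ref{cor:DP} are proved in Section~\ref{sec:nef}, and the remaining results in Section~\ref{sec:big}.

\section{Preliminaries}\label{sec:prelim}

Let $X$ be a reduced compact complex space; isolated points play no role and are discarded. Fix a Hermitian form $\omega$ on $X$ and a smooth closed representative $\theta$ of $\alpha$, with local potentials if $\alpha\in\HBC$. We normalize $\ddc\log|z|=\delta_0$. Inequalities between currents are tested on $\Reg X$, and we omit pull-back symbols for functions. We use a distance $d$ on $X$ which is comparable to the ambient Euclidean distance in local embeddings, and we write
\[
f^r(x):=\sup_{B(x,r)}f .
\]

We refer to \cite{Dem85} for forms and quasi-psh functions on $X$. A continuous function $X\to[-\infty,\infty)$ which is psh on $\Reg X$ is psh, that is, it locally extends to an ambient psh function \cite[Theorem~5.3.1]{FN80}. A smooth form which is semipositive on $\Reg X$ restricts to a semipositive form on every analytic subset, as one sees on a resolution.

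The class $\alpha$ is \emph{nef} if for each $\varepsilon>0$ there is a smooth $f$ with $\theta+\ddc f\ge-\varepsilon\omega$. It is \emph{big} if it contains a \emph{K\"ahler current} $T=\theta+\ddc\varphi\ge\varepsilon\omega$, with $\varphi$ quasi-psh and not identically $-\infty$ on any component. We denote by $E_+(T)$ the set of points at which the restriction of $T$ to some irreducible component has positive Lelong number in a local embedding. On a manifold we also write $E_+(\varphi)$.

Let $I$ be a coherent ideal with zero set $V(I)$. Using local generators $f_{jk}$ and cut-off functions $\chi_j$, put
\[
\ell_I:=\tfrac12\log\sum_{j,k}\chi_j^2|f_{jk}|^2-C\le-1 .
\]
Then $\ddc\ell_I\ge-C\omega$. We write $\ell_Z$ if $I$ is the ideal of an analytic set $Z$. By the \L ojasiewicz inequality, $V(I)\subset V(I')$ implies $\ell_I\ge C\ell_{I'}$.

All blow-ups have nowhere dense centers, and resolutions are taken to be blow-ups. A finite composition of blow-ups is the blow-up of a single ideal, whose zero set is the union of the images of the centers. If $\mu\colon X'\to X$ is the blow-up of $I$, then for small $\delta>0$
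\begin{equation}\label{eq:blowup}
\mu^*\omega+\delta\,\ddc\ell_I\ \text{ dominates a Hermitian form on }X';
\end{equation}
compare \cite[Lemmas~2.1 and~3.5]{DP04}.

A space is in \emph{class $\mathcal C$} if its components are bimeromorphic to compact K\"ahler manifolds. It then has a K\"ahler resolution, and its analytic subsets are in class $\mathcal C$ \cite{Fuj78,Var89}. A space is in class $\mathcal C$ as soon as a resolution carries a K\"ahler current \cite[Theorem~3.4]{DP04}. By \eqref{eq:blowup}, this holds if $X$ has a big class.

\begin{definition}\label{def:A}
A continuous function $\psi\colon X\to[-\infty,\infty)$ has \emph{analytic singularities} if $\psi=a\,\ell_{\mathfrak a}+O(1)$ for a rational $a>0$ and a coherent ideal $\mathfrak a$ with nowhere dense zero set $P(\psi)$. We let $\A(\theta)$ be the set of such $\psi$ with $\theta+\ddc\psi\ge\varepsilon\omega$ for some $\varepsilon>0$, and we put
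\[
\Ean(\alpha):=\bigcap_{\psi\in\A(\theta)}P(\psi).
\]
\end{definition}

Having analytic singularities is a local condition, because the integral closures of the local ideals glue. The set $\A(\theta)$ is stable under maxima. So if it is nonempty, then $\Ean(\alpha)=P(\psi)$ for some $\psi\in\A(\theta)$, by Noetherianity.

We will use Demailly's approximation theorem \cite[Proposition~3.7]{Dem92} in the following form.

\begin{theorem}\label{thm:Dem}
Let $\gamma$ be a smooth real $(1,1)$-form on a compact Hermitian manifold $(M,\omega_M)$, and let $\gamma+\ddc\varphi\ge0$. There are functions $\varphi_m$ with analytic singularities, smooth outside their poles, such that $\gamma+\ddc\varphi_m\ge-\varepsilon_m\omega_M$ with $\varepsilon_m\to0$, and
\[
\varphi\le\varphi_m\le\varphi^r+\frac Cm\log\frac1r+C_m\qquad(0<r\le1),
\]
with $C$ independent of $m$. In particular, $P(\varphi_m)\subset E_+(\varphi)$.
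\end{theorem}

The next fact is shown in the proof of \cite[Proposition~4.7]{Vu26}. We recall the argument.

\begin{lemma}\label{lem:lelong}
If $x\notin E_+(\theta+\ddc\varphi)$, then on every resolution of $X$ the Lelong numbers of $\varphi$ vanish at all points over $x$.
\end{lemma}

\begin{proof}
Work on one component near $x$. After adding a smooth function, $\varphi$ is psh and negative. Let $q$ be a finite local projection to a ball with $q^{-1}(q(x))=\{x\}$. The trace $q_*\varphi$ has zero Lelong number at $q(x)$ by \cite[Theorem~6]{Dem82}, and $\varphi\ge(q_*\varphi)\circ q$. Vanishing of a Lelong number is preserved under pull-back by holomorphic maps of generic maximal rank between manifolds \cite{Fav99,Kis00}.
\end{proof}

By the last fact, and since Lelong numbers cannot decrease under pull-back, the vanishing of all Lelong numbers over a point does not depend on the resolution.

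\begin{lemma}\label{lem:descent}
Let $\mu\colon X'\to X$ be the blow-up of $I$. Let $\psi'$ have analytic singularities on $X'$ and satisfy $\mu^*\theta+\ddc\psi'\ge\varepsilon\mu^*\omega$. For small rational $\delta>0$, the function $\psi'+\delta\ell_I$ descends to an element of $\A(\theta)$ with polar set $P=\mu(P(\psi'))\cup V(I)$.
\end{lemma}

\begin{proof}
Continuity and positivity are clear, so we only need to find the ideal. Write $\psi'=a\ell_{\mathfrak a}+O(1)$. Blow up $\mathfrak a$ to get $\rho\colon X''\to X$, and let $D$ and $E$ be the Cartier divisors on $X''$ defined by $\mathfrak a$ and $I$.

On a resolution of $X''$, the class $\{\theta\}-a\{D\}$ contains a positive current with bounded potential, so it is nef. Hence $-D$ is nef on the fibers of $\rho$. As $-D-NE$ is $\rho$-ample for large $N$, the $\mathbb Q$-divisor $-(aD+\delta E)$ is $\rho$-ample. For large divisible $m$, the sheaf $\Oh(-m(aD+\delta E))$ is therefore generated by its direct image $\mathfrak b$, an ideal of $\rho_*\Oh_{X''}$.

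The sheaf $\rho_*\Oh_{X''}/\Oh_X$ is supported in $P$, and $\mathfrak b$ vanishes on $\rho^{-1}(P)$. By the Nullstellensatz, a power $\mathfrak b^k$ lies in the conductor, so it is an ideal of $\Oh_X$. Then $\psi'+\delta\ell_I=\frac1{mk}\ell_{\mathfrak b^k}+O(1)$.
\end{proof}

\begin{lemma}\label{lem:basic}
The following assertions hold.

(i) If $\mu$ is the blow-up of $I$, then $\Ean(\mu^*\alpha)$ and $\mu^{-1}(\Ean(\alpha))$ agree outside $\mu^{-1}(V(I))$.

(ii) Let the blow-up $\pi$ of $J$ be a resolution, and let $\varphi$ be quasi-psh on it with $\pi^*\theta+\ddc\varphi\ge\varepsilon\pi^*\omega$. For every $\delta>0$ there is $\psi\in\A(\theta)$ with $\psi\ge\varphi+\delta\ell_J$ and $P(\psi)\subset\pi(E_+(\varphi))\cup V(J)$. In particular, $\A(\theta)\ne\varnothing$ if $\alpha$ is big.

(iii) $\Ean(\alpha)$ has no isolated point.
\end{lemma}

\begin{proof}
Assertion (i) follows from \eqref{eq:blowup} and Lemma~\ref{lem:descent}. For (ii), take $\delta$ small. By \eqref{eq:blowup}, $\varphi+\frac\delta2\ell_J$ is the potential of a K\"ahler current. Apply Theorem~\ref{thm:Dem} to it, and then Lemma~\ref{lem:descent}. For (iii), an isolated pole of $\psi$ is removed by replacing $\psi$ with $\max(\psi,C|z|^2-C')$ on a small ball around it, where $C'\gg C\gg1$.
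\end{proof}

Positivity on $\Reg X$ is weaker than positivity in the ambient space. Richberg's method \cite{Ric68} allows us to pass from one to the other.

\begin{lemma}\label{lem:Richberg}
Let $\psi\in\A(\theta)$ and $P=P(\psi)$. There is $\psi'\in\A(\theta)$ with $\psi'=\psi+O(1)$, smooth outside $P$, such that $\theta+\ddc\psi'$ is weakly K\"ahler on $X\setminus P$, and K\"ahler if $\theta$ has local potentials.
\end{lemma}

\begin{proof}
Suppose $\theta+\ddc\psi\ge4\varepsilon\omega$. Near $x\notin P$, choose ambient extensions $\tilde\theta$ and $\tilde\omega>0$, with $\tilde\theta$ closed if $\theta$ has local potentials. Let $q$ be a quadratic function with $\ddc q=\tilde\theta-3\varepsilon\tilde\omega$ at $x$. Then $q+\psi$ is continuous and psh near $x$, so it extends to an ambient psh function. By convolution and Dini's theorem, $\psi$ is near $x$ a uniform limit on $X$ of smooth ambient functions $\tilde\psi$ with $\tilde\theta+\ddc\tilde\psi>2\varepsilon\tilde\omega$.

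Take a locally finite cover of $X\setminus P$ by such neighborhoods. As in Richberg's proof, add small bump functions to sufficiently close approximants and take a regularized maximum. We obtain a smooth $\psi'$ with $|\psi'-\psi|\le1$ and $\theta+\ddc\psi'\ge\varepsilon\omega$.

It remains to check ambient positivity. Near a given point, $\psi'=M(\tilde\psi_1,\dots,\tilde\psi_k)$ with $M$ a regularized maximum and $\tilde\theta_i+\ddc\tilde\psi_i>0$. We may use a single embedding, after adding to $\tilde\psi_i$ the squared norm of equations of $X$ (see \cite[Lemma~2.1]{Vu26}). Let $a_i\ge0$ be the partial derivatives of $M$ at the point, so that $\sum a_i=1$. By convexity, at that point
\[
\sum a_i\tilde\theta_i+\ddc M(\tilde\psi_1,\dots,\tilde\psi_k)\ge\sum a_i(\tilde\theta_i+\ddc\tilde\psi_i)>0 .
\]
The left side extends $\theta+\ddc\psi'$, and it is closed if the $\tilde\theta_i$ are.
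\end{proof}

\section{Null loci and K\"ahler cones}\label{sec:nef}

The following criterion is used in the proofs of both main results. It is a form of the gluing over pinched neighborhoods of Collins--Tosatti \cite{CT15}. An ideal of $\Oh_Z$ is identified with its preimage in $\Oh_X$.

\begin{proposition}\label{prop:glue}
Let $Z\subset X$ be a connected compact submanifold of positive dimension, nowhere dense in $X$. Let $w\in\A(\theta|_Z)$, with $w=a\ell_\uu+O(1)$ on $Z$. Assume that there is an integer $M$ such that, for every $\delta>0$, some $\psi\in\A(\theta)$ satisfies
\begin{equation}\label{eq:criterion}
\psi\ge a\ell_\uu+\delta\ell_Z-O(1)\qquad\text{on }\{\ell_Z\le M\ell_\uu\}.
\end{equation}
Then $Z\not\subset\Ean(\alpha)$.
\end{proposition}

\begin{proof}
Blow up $\uu$, then $\uu^M+I_Z$, and then further centers so that the strict transform $Z'$ of $Z$ is smooth. The composition $\mu\colon X'\to X$ is the blow-up of an ideal $I$ with $V(I)=V(\uu)$. Near a point of $Z'$, the invertible ideal generated by $\uu^M+I_Z$ cannot be generated by a function vanishing on $Z'$. So it is generated by an element of $\uu^M$, and $\ell_Z-M\ell_\uu\to-\infty$ along $Z'$. Thus \eqref{eq:criterion} holds on a fixed neighborhood of $Z'$.

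For a small rational $\kappa>0$, the form
\[
\beta:=\mu^*\theta+\ddc(a\ell_\uu+\kappa\ell_I)
\]
extends smoothly across the exceptional divisor. By \eqref{eq:blowup}, $\beta|_{Z'}+\ddc(w-a\ell_\uu)$ is a K\"ahler current on $Z'$, and its potential is bounded. Theorem~\ref{thm:Dem} gives a smooth function $f$, which we extend to $X'$, with $(\beta+\ddc f)|_{Z'}>0$. Add to $f$ a large multiple of $\sum\chi_j^2|g_{jk}|^2$, where the $g_{jk}$ generate the ideal of $Z'$ in local ambient spaces. Then $\beta+\ddc f$ is Hermitian near the closure of a small neighborhood $U$ of $Z'$. Put
\[
\Psi:=a\ell_\uu+\kappa\ell_I+f .
\]

Near $\partial U$, the zero set of $I_Z\Oh_{X'}$ lies in that of $I\Oh_{X'}$, so $\ell_Z\ge C\ell_I$ there. Choose $\delta\le\kappa/C$. Then \eqref{eq:criterion} gives $\psi\ge\Psi-C'$ near $\partial U$. Let $\psi'$ be $\max(\psi,\Psi-C')$ on $U$ and $\psi$ outside $U$. It has analytic singularities, satisfies $\mu^*\theta+\ddc\psi'\ge\varepsilon\mu^*\omega$ for some $\varepsilon>0$, and is finite at a general point of $Z'$. We conclude by Lemma~\ref{lem:descent}.
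\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nef}]
We first show that $\Null(\alpha)\subset\EnK(\alpha)$, following \cite[Proposition~4.7]{Vu26}. Let $V\not\subset\EnK(\alpha)$ be irreducible of dimension $k>0$. Choose a current $T\ge\varepsilon\omega$ in $\alpha$ and a point $x\in V\setminus E_+(T)$. Let $\pi$ be a resolution with a K\"ahler form $\Omega$, let $F$ be a component of $\pi^{-1}(V)$ mapping onto $V$, and put $r=\dim F-k$.

By Lemma~\ref{lem:lelong} and Theorem~\ref{thm:Dem}, for every $\delta>0$ the class $\pi^*\alpha+\delta\{\Omega\}$ contains a current $\ge\varepsilon\pi^*\omega$ with analytic singularities and no pole over $x$. On a suitable K\"ahler resolution of $F$, this current pulls back to $R+[D]$, where $D$ is effective and $R\ge\varepsilon\pi^*\omega$ has bounded potentials. The classes of $R$ and $R+[D]$ are both nef, so
\[
\int_F(\pi^*\theta+\delta\Omega)^k\wedge\Omega^r\ge\int R^k\wedge\Omega^r\ge\varepsilon^k\int_F\pi^*\omega^k\wedge\Omega^r>0 .
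\]
As $\delta\to0$, the left side tends to a positive multiple of $\int_V\alpha^k$. Hence $\int_V\alpha^k>0$, which proves the inclusion.

Next we show that $\Ean(\alpha)\subset\Null(\alpha)$. Let $Z$ be a component of $\Ean(\alpha)$. It is nowhere dense, and $\dim Z>0$ by Lemma~\ref{lem:basic}(iii). Since $\alpha$ is nef, $\int_Z\alpha^{\dim Z}\ge0$; suppose that it is positive. Blowing up $X$ along a proper subspace of $Z$ and using Lemma~\ref{lem:basic}(i), we may assume that $Z$ is a K\"ahler manifold. Write $\Ean(\alpha)=P(\psi_0)=Z\cup Y$, where $Y$ is the union of the other components.

A nef class with positive top self-intersection on a compact K\"ahler manifold contains a K\"ahler current \cite[Theorem~0.5]{DP04}. So there is $w\in\A(\theta|_Z)$, say $w=a\ell_\uu+O(1)$. After adding a small multiple of $\ell_Y$ to $w$, we have $Z\cap Y\subset V(\uu)$. Then $\max(\ell_Z,\ell_Y)\ge C\ell_\uu$. For $M>C$ it follows that on $\{\ell_Z\le M\ell_\uu\}$
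\[
\ell_Y\ge C\ell_\uu\ge C'\ell_Z,\qquad\text{hence}\qquad\psi_0\ge C''\ell_Z .
\]
For every rational $s\in(0,1)$, nefness provides a smooth $f$ with $s\psi_0+(1-s)f\in\A(\theta)$. These functions satisfy \eqref{eq:criterion} as $s\to0$. Proposition~\ref{prop:glue} gives $Z\not\subset\Ean(\alpha)$, a contradiction.

In view of \eqref{eq:three}, the four sets coincide. The last assertion is Lemma~\ref{lem:Richberg}, applied to a function $\psi\in\A(\theta)$ with $P(\psi)=\Ean(\alpha)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DP}]
A weakly K\"ahler class is nef and lies in $\widetilde{\mathcal P}$. Conversely, let $\alpha\in\widetilde{\mathcal P}$ be nef. By \cite[Theorem~0.5]{DP04}, its pull-back to each component of a K\"ahler resolution contains a K\"ahler current. So $\alpha$ is big by Lemma~\ref{lem:basic}(ii). Its null locus is empty, and Theorem~\ref{thm:nef} shows that $\alpha\in\widetilde{\mathcal K}$, and that $\alpha\in\mathcal K$ if $\alpha\in\HBC$. The last assertion follows because $\widetilde{\mathcal K}$ and $\mathcal K$ are open and convex, while nefness is a closed condition.
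\end{proof}

\section{Non--K\"ahler loci of big classes}\label{sec:big}

We begin by showing that nefness cannot be removed from Theorem~\ref{thm:nef}, nor local irreducibility from Theorem~\ref{thm:big}.

\begin{example}\label{ex}
Let $S$ be the blow-up of $\mathbb P^2$ at a point, with line class $H$ and exceptional curve $E$. Embed $S$ in $\mathbb P^4$ by $2H-E$, so that the fibers of its ruling are lines. Place two copies $S_1,S_2$ in two $4$-planes of $\mathbb P^7$ which meet exactly along a common ruling $Z$, in such a way that $E_1\cap Z\ne E_2\cap Z$. The bundles $H_i+2E_i$ both have degree $3$ on $Z$, so they glue to a line bundle $L$ on $X=S_1\cup S_2$. Let $\alpha=c_1(L)$.

Every positive current in $\alpha|_{S_i}$ dominates $2[E_i]$. If a positive current in $\alpha$ had a potential not identically $-\infty$ on $Z$, its restriction to $Z$ would be a positive measure of mass $3$ with two atoms of mass at least $2$. So all potentials are $-\infty$ on $Z$. By Lemma~\ref{lem:lelong}, a potential with weak analytic singularities is locally bounded outside its positive Lelong locus. Hence $Z\subset\Eas(\alpha)$.

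On the other hand, let $\varphi_i$ be a potential on $S_i$ of the sum of $(2+\varepsilon)[E_i]$ and a K\"ahler form in $H_i-\varepsilon E_i$. For small $\delta>0$, the functions $\varphi_i-\delta\log(-\ell_Z)$ are $-\infty$ on $Z$, so they glue to a potential of a K\"ahler current on $X$. Its Lelong numbers vanish outside $E_1\cup E_2$. Thus $\alpha$ is big and $\EnK(\alpha)=E_1\cup E_2$ does not contain $Z$.
\end{example}

Theorem~\ref{thm:big} and Corollary~\ref{cor:BBP} will be deduced from the next result.

\begin{proposition}\label{prop:key}
Let $X$ be locally irreducible. Let $Z$ be an irreducible analytic subset of positive dimension which either is not contained in $\Sing X$ or is a component of $\Sing X$. Assume that on a resolution $\pi$ there is a quasi-psh function $\varphi$ with $\pi^*\theta+\ddc\varphi\ge\varepsilon\pi^*\omega$ whose Lelong numbers vanish over some point of $Z$. Then $Z\not\subset\Ean(\alpha)$.
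\end{proposition}

By Siu's theorem, $\pi(E_+(\varphi))$ is a countable union of analytic sets, none of which contains $Z$. If $Z\not\subset\Sing X$, the proposition follows from Lemma~\ref{lem:basic}(ii), applied to a resolution with $V(J)=\Sing X$.

So let $Z$ be a component of $\Sing X$. We may assume $X$ irreducible, of dimension $n$. Blow up a proper subspace of $Z$, and use \eqref{eq:blowup} and Lemma~\ref{lem:basic}(i). After rescaling $\omega$ we reach the following situation, which we keep until the proposition is proved.

\begin{itemize}
\item $Z$ is a connected submanifold with a K\"ahler form $\omega_Z$. There is an analytic set $\Sigma\not\supset Z$ such that $\Sing X\subset Z\cup\Sigma$ and $X$ is locally irreducible along $Z\setminus\Sigma$.
\item $\pi\colon\tilde X\to X$ is a resolution, equal to the blow-up of an ideal $J$ with $V(J)\subset Z\cup\Sigma$. The set $\pi^{-1}(Z)$ is a divisor with smooth components $F_i$. We fix a Hermitian form $\tilde\omega$ on $\tilde X$.
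\item $\pi^*\theta+\ddc\varphi\ge\pi^*\omega$, and the Lelong numbers of $\varphi$ vanish over very general points of $Z$.
\end{itemize}

Choose a proper analytic subset $Z_1\subset Z$ containing $Z\cap\Sigma$, outside of which all the maps $F_i\to Z$ are submersions. Put $\sigma=e^{\ell_{Z_1}}$ on $Z$ and $F_z=\pi^{-1}(z)$. For $z\notin Z_1$, the fiber $F_z$ is connected, by local irreducibility and Zariski's main theorem. It is a union of a bounded number of manifolds, namely the connected components of the sets $F_i\cap F_z$.

For a small rational $c>0$, define on $\tilde X$
\[
K_c(y):=\inf_{0<r\le1}\big(\varphi^r(y)-c\log r\big).
\]
This function increases with $c$, and it is finite where the Lelong number of $\varphi$ is less than $c$. Changing the distance by a bounded factor, or the upper bound on $r$, changes $K_c$ by a bounded amount. From now on, \emph{the constants $C$, $L$, $M$, $N$ are independent of $c$, whereas $O(1)$ denotes a bound which may depend on $c$.}

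We will twice use the following standard patching. Let $f_j$ be quasi-psh functions on the members of a fixed finite cover, with $|f_j-f_k|\le a$ on overlaps. Fix smooth functions $\chi_j$ with values in $[-1,0]$, equal to $0$ on a smaller cover and to $-1$ near the boundary of the $j$-th set. Then $\max_j(f_j+2a\chi_j)$ is globally quasi-psh, and its loss of positivity is at most $Ca$ times a fixed Hermitian form.

\begin{lemma}\label{lem:att}
(i) There is a quasi-psh function $v_c=K_c+O(1)$ on $\tilde X$ with
\[
\pi^*\theta+\ddc v_c\ge\pi^*\omega-Cc\,\tilde\omega .
\]

(ii) There is $\kappa_c>0$ with the following property. If $K_{c/2}(y_0)>-\infty$ and
\[
d(y,y_0)\le\kappa_c\exp\Big(\tfrac2c\,(K_{c/2}-K_c)(y_0)\Big),
\]
then $|K_c(y)-K_c(y_0)|\le O(1)$.
\end{lemma}

\begin{proof}
(i) This is Kiselman's attenuation; compare \cite{Dem94}. Put $\gamma=\pi^*(\theta-\omega)$ and work in a chart. For $|h|\le1$ and $0<|\lambda|<c$,
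\[
\ddc_{y,\lambda}\big(\varphi(y+\lambda h)+C|\lambda|\big)\ge-\gamma-Cc\,\tilde\omega,
\]
where the forms on the right depend only on $y$. Indeed, the pull-back of $\gamma$ by $y+\lambda h$ differs from $\gamma$ by at most $C(|\lambda||dy|^2+|d\lambda|^2/|\lambda|)$, and $\ddc|\lambda|$ is a positive multiple of $|d\lambda|^2/|\lambda|$. Take the supremum over $h$ and apply Kiselman's minimum principle \cite{Kis78}. The function
\[
f_j=\inf_{0<r<c}(\varphi^r+Cr-c\log r),
\]
defined with the balls of the $j$-th chart, then satisfies $\gamma+\ddc f_j\ge-Cc\,\tilde\omega$. Balls in two charts are comparable up to a fixed factor, so $|f_j-f_k|\le Cc$. Patching gives $v_c$.

(ii) We may work in a chart and assume that $\varphi$ is psh. Put $\Delta=(K_c-K_{c/2})(y_0)$ and $t=\kappa_ce^{-2\Delta/c}$, and let $|y-y_0|\le t$. Choose $R$ with $\varphi^R(y_0)-c\log R\le K_c(y_0)+1$. Then $K_{c/2}(y_0)\le K_c(y_0)+1+\frac c2\log R$, so $R\ge8t$ if $\kappa_c$ is small.

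The function $g(r)=\varphi^r(y)-c\log r$ is convex in $\log r$. By inclusion of balls, $g(R/2)\le K_c(y_0)+2$, and $g(r)\ge K_c(y_0)-1$ for $r\ge2t$. Moreover, for small $\kappa_c$,
\[
g(2t)\ge\varphi^t(y_0)-c\log(2t)\ge K_{c/2}(y_0)+\tfrac c2\log\tfrac1t-1\ge K_c(y_0)+2\ge g(R/2).
\]
By convexity, $g\ge g(2t)$ on $(0,2t]$. Hence $|\inf g-K_c(y_0)|\le2$.
\end{proof}

The next lemma compares the values of $K_c$ along a fiber. It is essential that the loss be only logarithmic in $\sigma$.

\begin{lemma}\label{lem:izumi}
There is $L\ge1$ such that, for small $c$, all $z\in Z\setminus Z_1$ and all $y,y'\in F_z$,
\[
K_c(y')\le K_{Lc}(y)-Lc\log\sigma(z)+O(1).
\]
\end{lemma}

\begin{proof}
Since $F_z$ is connected and has a bounded number of components, we can iterate along a chain of components. So we may assume that $y$ and $y'$ lie on one connected component $\Gamma$ of $F_i\cap F_z$.

The statement is local on $Z$. Let $W\subset X$ be an open set which is a closed analytic subset of a ball, with coordinates $x$, and on which $J$ has $k+1$ generators. Then $\tilde W=\pi^{-1}(W)\subset W\times\mathbb P^k$. We let $z$ vary in a compact semianalytic subset of $W$. The manifolds $\Gamma\subset\mathbb P^k$ have finitely many Hilbert polynomials. So for every large $e$, the bundle $\Oh_\Gamma(e)$ has no higher cohomology and its sections come from forms of degree $e$, for all $\Gamma$ at once \cite[Lecture~14]{Mum66}.

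Fix such an $e$. We claim that, for the Fubini--Study norm and $0<r\le1$,
\begin{equation}\label{eq:poly}
\sup_\Gamma|s|\le C\,(r\sigma(z))^{-C}\sup_{\Gamma\cap B(y,r)}|s|\qquad\text{for all }s\in H^0(\Gamma,\Oh(e)).
\end{equation}
Let $\Lambda(z,r)$ be the best constant, over all $\Gamma$, $y$ and $s$, in the inequality between these two suprema. The pairs $(y,y')$ lying on a common $\Gamma$ form a union of connected components of $\{(y,y')\in F_i^2:\pi(y)=\pi(y')\notin Z_1\}$, hence a subanalytic set. Also, $s$ ranges over a fixed finite-dimensional space of forms. Therefore $1/\Lambda$ is a bounded subanalytic function. Locally over $Z\setminus Z_1$ the spaces $H^0(\Gamma,\Oh(e))$ form vector bundles, and a nonzero section cannot vanish on an open subset of $\Gamma$. So $\Lambda$ is locally bounded on $\{r\sigma>0\}$, and \eqref{eq:poly} follows from the \L ojasiewicz inequality \cite{BM88}.

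The manifold $\tilde W$ is K\"ahler and weakly pseudoconvex. By Lemma~\ref{lem:att}(i),
\[
\ddc(v_c/c)\ge-c^{-1}\pi^*\theta-C\tilde\omega .
\]
We may thus fix $e$ \emph{independently of $c$} so that $\Oh(e)\otimes K_{\tilde X}^{-1}$, with the extra weight $v_c/c+B_c|x|^2$ for a large constant $B_c$, has curvature at least any prescribed multiple of $\tilde\omega$. Assume $v_c(y')>-\infty$. Apply the Ohsawa--Takegoshi theorem \cite{OT87} on a coordinate ball around $y'$, cut off, and correct by H\"ormander's estimate with a logarithmic pole of order $n$ at $y'$. We get $s\in H^0(\tilde W,\Oh(e))$ with
\[
|s(y')|=e^{v_c(y')/c},\qquad\int_{\tilde W}|s|^2e^{-2v_c/c}\,\tilde\omega^n\le O(1).
\]
By the mean value inequality, $|s|\le O(1)\,r^{-n}e^{v_c^{2r}(y)/c}$ on $B(y,r)$ for small $r$. By the definition of $K_c$, we have $v_c^{2r}(y)\le\varphi^{3r}(y)-c\log r+O(1)$. Together with \eqref{eq:poly}, this gives
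\[
K_c(y')\le\varphi^{3r}(y)-Cc\log r-Cc\log\sigma(z)+O(1).
\]
Take the infimum over $r$.
\end{proof}

We now pass from $\tilde X$ to $Z$ by averaging. Let $F_1$ be a component which maps onto $Z$, and let $p\colon F_1\to Z$ be the projection, of relative dimension $q$. As $p$ is projective, $F_1$ has a K\"ahler form $\Omega$. For a function $f$ on $F_1$, put
\[
\bar f:=p_*(f\,\Omega^q)/p_*(\Omega^q)\qquad\text{on }Z\setminus Z_1;
\]
the denominator is a positive constant. Write the closed positive current $p_*(\Omega^{q+1})$ as a smooth form plus $\ddc\chi$, with $\chi\le0$ quasi-psh on $Z$. The function $v_c$ is not identically $-\infty$ on $F_1$. By Lemma~\ref{lem:att}(i), for a suitable constant $C_0$, the function $\bar v_c+C_0c\chi$ extends to a quasi-psh function on $Z$ with
\begin{equation}\label{eq:avg}
\theta|_Z+\ddc(\bar v_c+C_0c\chi)\ge\omega|_Z-Cc\,\omega_Z .
\end{equation}

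The following lemma says that $K_c$ is nearly constant on a tube around $Z$ whose radius $\tau$ is such that $c\log\tau$ costs little positivity.

\begin{lemma}\label{lem:radius}
For small $c$ there are a number $\eta=\eta(c)\ge c$, tending to $0$ with $c$, and a continuous function $\tau\colon Z\to[0,\frac14]$ with $\tau\le\sigma$, such that:

(i) $\log\tau$ has analytic singularities, and $\ddc(c\log\tau)\ge-\eta\,\omega_Z$;

(ii) if $\tau(z)>0$, then $K_c$ is finite on $\pi^{-1}(B(z,\tau(z)))$, with oscillation at most $c\log(1/\tau(z))$.
\end{lemma}

\begin{proof}
Put $u_c=\bar v_c+\chi$. By \eqref{eq:avg}, there is a fixed K\"ahler form $\Theta$ on $Z$ with $\Theta+\ddc u_c\ge\omega_Z$ for all small $c$. Also $u_{c'}\le u_c+O(1)$ for $c'<c$. The non-pluripolar Monge--Amp\`ere masses $m(u_c)$ of these currents are therefore monotone in $c$ \cite{WN19} and bounded below by a positive constant. So $m(u_{c/2L})/m(u_{Lc})\to1$ as $c\to0$.

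We use \cite[Lemma~4.3]{DDL21}: if $u\le v$ are $\Theta$-psh, $b>1$ and
\[
m(u)>(1-b^{-\dim Z})\,m(v),
\]
then some $\Theta$-psh function $h$ satisfies $h+(b-1)v\le bu$. It provides $\eta_0=\eta_0(c)\to0$, with $\eta_0\ge c$, and a $\Theta$-psh function $h\le0$ such that
\[
\bar K_{c/2L}-\bar K_{Lc}\ge\eta_0h-O(1)\qquad\text{almost everywhere on }Z .
\]
Average Lemma~\ref{lem:izumi} once in $y'$, with $c/2L$ in place of $c$, and once in $y$. For almost every $z$ and all $y_0,y_1\in F_z$, the values below are finite and
\begin{equation}\label{eq:gap}
K_{c/2}(y_0)-K_c(y_1)\ge H_0(z)-O(1),\qquad H_0:=\eta_0h+2Lc\log\sigma .
\end{equation}
In particular, the oscillation of $K_c$ on $F_z$ is at most $-H_0(z)+O(1)$.

The function $\sigma(z)\,d(y,F_z)$ is continuous on $\tilde X\times Z$, because $F_z$ varies continuously outside $Z_1$. It vanishes when $\pi(y)=z$. Up to bounded factors it is locally subanalytic, so the \L ojasiewicz inequality gives
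\[
\sigma(z)\,d(y,F_z)\le C\,d(\pi(y),z)^{1/C}.
\]
Put $H=C_1H_0-B_c$, where $C_1$ is large and independent of $c$, and then $B_c$ is large. If $d(\pi(y),z)\le e^{H(z)/c}$, then by \eqref{eq:gap} with $y_1=y_0$, Lemma~\ref{lem:att}(ii) applies to $y$ and a nearest point $y_0\in F_z$. Consequently, for almost every $z$,
\begin{equation}\label{eq:star}
|K_c(y)-\bar K_c(z)|\le-H(z)\qquad\text{whenever }d(\pi(y),z)\le e^{H(z)/c}.
\end{equation}
Note that $\ddc H\ge-C\eta_0\,\omega_Z$.

Let $H_m$ be given by Theorem~\ref{thm:Dem}, with $m$ so large that $\ddc H_m\ge-2C\eta_0\,\omega_Z$ and $H^r\ge H_m+\frac c4\log r-O(1)$ for all $r$. Define
\[
\log\tau:=\frac4cH_m+\log\sigma-B'_c .
\]
For large $B'_c$ we have $\tau\le\min(\sigma,\frac14)$, and (i) holds with $\eta$ a fixed multiple of $\eta_0$. Taking $r=\tau(z)>0$ and increasing $B'_c$, we also get $H^{\tau(z)}(z)>\frac c2\log\tau(z)$. The supremum of a quasi-psh function on a ball equals its essential supremum. So there is $z'\in B(z,\tau(z))$ satisfying \eqref{eq:star} with $H(z')\ge\frac c2\log\tau(z)$. Then $e^{H(z')/c}\ge\sqrt{\tau(z)}\ge2\tau(z)$, and \eqref{eq:star} at $z'$ gives (ii).
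\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:key}]
We construct a potential on a tube around $Z$ and glue it to $v_c$. The parameters are chosen in the following order: large integers $M$ and $N$, then a small $c$, then a small $\kappa\in(0,1)$.

\medskip\noindent\emph{Step 1. The tube.} Let
\[
U:=\{x\in X:\ d(x,z)<\kappa\,\tau(z)^M\text{ for some }z\in Z\}.
\]
Let $x\in\overline U\setminus Z$ and put $t=d(x,Z)\le\kappa$. There is $z\in Z$ with $t\le d(x,z)\le\tau(z)^M$. If $M\ge4$, then $B(x,\sqrt t)\subset B(z,\tau(z))$, so by Lemma~\ref{lem:radius}
\begin{equation}\label{eq:osc}
\osc_{\pi^{-1}(B(x,\sqrt t))}K_c\le c\log(1/t).
\end{equation}
Since $Z\cap\Sigma\subset Z_1$, we have $d(z,\Sigma)\ge\sigma(z)^C\ge\tau(z)^C$. Fix $M$ so large that this forces $d(x,\Sigma)\ge t$. As $V(J)\subset Z\cup\Sigma$, we obtain
\begin{equation}\label{eq:J}
\ell_J(x)\ge C\log t .
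\end{equation}

\medskip\noindent\emph{Step 2. A potential on $Z$.} Let $u$ be an approximant of $\bar v_c+C_0c\chi$ given by Theorem~\ref{thm:Dem}, with $m$ so large that $C/m\le c$ and $\varepsilon_m\le c$. Put
\[
w:=u+Nc\log\tau .
\]
By \eqref{eq:avg} and Lemma~\ref{lem:radius}(i), for small $c$ we have $w\in\A(\theta|_Z)$ and $\theta+\ddc w\ge\frac12\omega$ on $Z$.

Let $x$ and $t$ be as in Step 1, and let $y\in\pi^{-1}(x)$. By \eqref{eq:osc} and the upper bound in Theorem~\ref{thm:Dem},
\begin{equation}\label{eq:upper}
w\le u\le K_c(y)+2c\log(1/t)+O(1)\qquad\text{on }Z\cap B(x,\tfrac12\sqrt t).
\end{equation}
Recall that the mean of an $\omega_Z$-psh function $f$ on a small ball of radius $r$ is at least $\sup_Zf+C\log r$. Apply this to fixed multiples of $\chi$ and to $c\eta^{-1}\log\tau$, and use $u\ge\bar v_c+C_0c\chi$ and \eqref{eq:osc}. For every ball $B'\subset Z\cap B(x,\sqrt t)$ of radius comparable to $t$, we get
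\begin{equation}\label{eq:lower}
\sup_{B'}w\ge K_c(y)-CN\eta\log(1/t)-O(1).
\end{equation}
The bounds $O(1)$ in \eqref{eq:upper} and \eqref{eq:lower} do not depend on $\kappa$.

In a chart of $Z$, the function $w^r(z)$ is convex in $\log r$ up to an error $Cr^2$. Compare the radii $t$ and $\sqrt t$ by means of \eqref{eq:upper} and \eqref{eq:lower}. If $\kappa$ is small, then for any fixed $C'$,
\begin{equation}\label{eq:slope}
w^{C'r}(z)-w^r(z)\le CN\eta\qquad\text{if }d(x,z)\le C't\text{ and }t/C'\le r\le C't .
\end{equation}

\medskip\noindent\emph{Step 3. Extension to the tube.} Cover $Z$ by finitely many ambient charts with coordinates $(z,\zeta)$ in which $Z=\{\zeta=0\}$. In the $j$-th chart put
\[
\Psi_j(z,\zeta):=w^{|\zeta|}(z)+C_2|\zeta|^2=\sup_{\|A\|\le1}w(z+A\zeta)+C_2|\zeta|^2,
\]
where $A$ runs over complex linear maps. Each $p_A(z,\zeta)=z+A\zeta$ is a holomorphic retraction onto $Z$, and
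\[
\theta+\ddc(w\circ p_A)\ge\theta+p_A^*\big((\tfrac12\omega-\theta)|_Z\big).
\]
The right side is a smooth form independent of $c$, which equals $\frac12\omega$ on $TZ$. So we can fix $C_2$ and $\varepsilon_0>0$, independently of $c$, such that $\theta+\ddc\Psi_j\ge2\varepsilon_0\omega$ on a fixed neighborhood of $Z$.

On $Z$ all the $\Psi_j$ equal $w$. At a point $x\in U\setminus Z$, the balls defining $\Psi_j(x)$ and $\Psi_k(x)$ have radii comparable to $t$ and lie within distance $Ct$ of $x$. By \eqref{eq:slope}, $|\Psi_j-\Psi_k|\le CN\eta$ on $U$. For small $c$, patching yields a quasi-psh function $\Psi=\Psi_j+O(1)$ on $U$ with $\theta+\ddc\Psi\ge\varepsilon_0\omega$.

\medskip\noindent\emph{Step 4. Gluing.} By \eqref{eq:blowup} and Lemma~\ref{lem:att}(i), there is a constant $C_3$ such that, for small $c$, the function $\varphi_1:=v_c+C_3c\,\ell_J$ satisfies $\pi^*\theta+\ddc\varphi_1\ge\frac12\pi^*\omega$.

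Let $x\in\partial U\setminus Z$ and $y\in\pi^{-1}(x)$. By \eqref{eq:J},
\[
\varphi_1(y)\ge K_c(y)-Cc\log(1/t)-O(1).
\]
As $x\notin U$, we have $\kappa\tau(z')^M\le d(x,z')$ for every $z'\in Z$. Hence $\log\tau\le\frac1M\log t+O(1)$ on the ball defining $\Psi_j(x)$. With \eqref{eq:upper}, this gives
\[
\Psi_j(x)\le K_c(y)-\Big(\frac NM-2\Big)c\log(1/t)+O(1).
\]
We fix $N\ge M(C+2)$, with $C$ the constant in the lower bound for $\varphi_1$. Then $\Psi_j(x)\le\varphi_1(y)+O(1)$. If instead $x\in\partial U\cap Z$, then $\tau(x)=0$ and $\Psi_j(x)=-\infty$.

The $\Psi_j$ are upper semicontinuous. So after subtracting a constant from $\Psi$, we have $\limsup\Psi\le\varphi_1$ at every boundary point of $\pi^{-1}(U)$. The function $\varphi_2$ equal to $\max(\Psi,\varphi_1)$ on $\pi^{-1}(U)$ and to $\varphi_1$ elsewhere is therefore quasi-psh, and
\[
\pi^*\theta+\ddc\varphi_2\ge\min(\varepsilon_0,\tfrac12)\,\pi^*\omega .
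\]

\medskip\noindent\emph{Step 5. Conclusion.} All the parameters are now fixed. By Lemma~\ref{lem:basic}(ii) applied to $\varphi_2$, and by \eqref{eq:J}, for every $\delta>0$ there is $\psi\in\A(\theta)$ with
\[
\psi\ge\Psi+\delta\ell_Z-O(1)\qquad\text{on }U .
\]
Write $w=a\ell_\uu+O(1)$, and note that $\{\tau=0\}\subset V(\uu)$. Let $M'$ be large, and let $x=(z,\zeta)\notin Z$ satisfy $\ell_Z(x)\le M'\ell_\uu(x)$. The generators of $\uu$ are Lipschitz, so $\ell_\uu(z)=\ell_\uu(x)+O(1)$. By the \L ojasiewicz inequality, $\tau$ is bounded below on $Z$ by a power of $e^{\ell_\uu}$. Hence $x\in U$ if $M'$ is large enough, and
\[
\Psi(x)\ge w(z)-O(1)\ge a\ell_\uu(x)-O(1).
\]
Thus \eqref{eq:criterion} holds with $M'$ in place of $M$, and Proposition~\ref{prop:glue} gives $Z\not\subset\Ean(\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:big}]
Let $Z$ be a component of $\Ean(\alpha)$. By Lemma~\ref{lem:basic}(iii), $\dim Z>0$. If $Z\not\subset\EnK(\alpha)$, Lemma~\ref{lem:lelong} provides a function $\varphi$ as in Proposition~\ref{prop:key}. By that proposition, $Z$ must be contained in $\Sing X$ without being one of its components. This is impossible if $\dim\Sing X\le1$.
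\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BBP}]
Recall that $\NNef(D)$ is the union of the centers of the divisorial valuations $v$ with $v_{\mathrm{num}}(D)>0$, and that $\NNef(D)\subset\mathbf B_-(D)$ \cite{BBP13}. The set $\mathbf B_-(D)$ is the union of the stable base loci $\mathbf B(D+A)$, where $A$ runs through a sequence of ample $\mathbb R$-divisors tending to $0$ with $D+A$ a $\mathbb Q$-divisor \cite[Section~2]{CD13}. Fix such an $A$ and put $\alpha=c_1(D+A)$.

We claim that $\mathbf B(D+A)\subset\Ean(\alpha)$. Let $\psi=a\ell_{\mathfrak a}+O(1)$ lie in $\A(\theta)$, and let $\mu$ be the normalized blow-up of $\mathfrak a$, with divisor $E$. For small $\varepsilon>0$, the class of $\mu^*(D+A-\varepsilon A)-aE$ contains a positive current with bounded potential, so it is nef. For small $\delta>0$, the divisor $\varepsilon\mu^*A-\delta E$ is ample. Hence $\mu^*(D+A)-(a+\delta)E$ is ample. Since $X$ is normal, $\mathbf B(D+A)\subset V(\mathfrak a)$, which proves the claim.

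Now let $Z$ be a component of $\Ean(\alpha)$ and suppose that there is a point $z\in Z\setminus\NNef(D)$. Let $\pi$ be a resolution and $y\in\pi^{-1}(z)$. The valuation $\operatorname{ord}_y$ has center $z$. So there are effective $\mathbb R$-divisors numerically equivalent to $\pi^*(D+\frac12A)$ with arbitrarily small multiplicity at $y$. A current with minimal singularities in this class therefore has zero Lelong numbers over $z$. Adding the pull-back of a K\"ahler form in $c_1(\frac12A)$, we obtain a function $\varphi$ as in Proposition~\ref{prop:key}. With Lemma~\ref{lem:basic}(iii), it follows that $0<\dim Z<\dim\Sing X$. Both assertions follow.
\end{proof}

\begin{thebibliography}{DDL21}
\small

\bibitem[BBP13]{BBP13} S.~Boucksom, A.~Broustet, G.~Pacienza, Uniruledness of stable base loci of adjoint linear systems via Mori theory, \emph{Math. Z.} 275 (2013).

\bibitem[BM88]{BM88} E.~Bierstone, P.~Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988).

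\bibitem[Bou04]{Bou04} S.~Boucksom, Divisorial Zariski decompositions on compact complex manifolds, \emph{Ann. Sci. \'Ec. Norm. Sup.} 37 (2004).

\bibitem[CD13]{CD13} S.~Cacciola, L.~Di~Biagio, Asymptotic base loci on singular varieties, \emph{Math. Z.} 275 (2013).

\bibitem[CT15]{CT15} T.~Collins, V.~Tosatti, K\"ahler currents and null loci, \emph{Invent. Math.} 202 (2015).

\bibitem[CT16]{CT16} T.~Collins, V.~Tosatti, A singular Demailly--P\u{a}un theorem, \emph{C. R. Math.} 354 (2016).

\bibitem[Dan24]{Dan24} Q.-T.~Dang, Hermitian null loci, arXiv:2404.01126.

\bibitem[DDL21]{DDL21} T.~Darvas, E.~Di~Nezza, C.~H.~Lu, The metric geometry of singularity types, \emph{J. Reine Angew. Math.} 771 (2021).

\bibitem[Dem82]{Dem82} J.-P.~Demailly, Sur les nombres de Lelong associ\'es \`a l'image directe d'un courant positif ferm\'e, \emph{Ann. Inst. Fourier} 32 (1982).

\bibitem[Dem85]{Dem85} J.-P.~Demailly, Mesures de Monge--Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines, \emph{M\'em. Soc. Math. France} 19 (1985).

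\bibitem[Dem92]{Dem92} J.-P.~Demailly, Regularization of closed positive currents and intersection theory, \emph{J. Algebraic Geom.} 1 (1992).

\bibitem[Dem94]{Dem94} J.-P.~Demailly, Regularization of closed positive currents of type $(1,1)$ by the flow of a Chern connection, \emph{Aspects Math.} E26, Vieweg, 1994.

\bibitem[DHP24]{DHP24} O.~Das, C.~Hacon, M.~P\u{a}un, On the 4-dimensional minimal model program for K\"ahler varieties, \emph{Adv. Math.} 443 (2024).

\bibitem[DP04]{DP04} J.-P.~Demailly, M.~P\u{a}un, Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold, \emph{Ann. of Math.} 159 (2004).

\bibitem[Fav99]{Fav99} C.~Favre, Note on pull-back and Lelong number of currents, \emph{Bull. Soc. Math. France} 127 (1999).

\bibitem[FN80]{FN80} J.~E.~Forn\ae ss, R.~Narasimhan, The Levi problem on complex spaces with singularities, \emph{Math. Ann.} 248 (1980).

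\bibitem[Fuj78]{Fuj78} A.~Fujiki, Closedness of the Douady spaces of compact K\"ahler spaces, \emph{Publ. RIMS} 14 (1978).

\bibitem[HLX26]{HLX26} C.~Hacon, Y.~Li, L.~Xie, Fujiki class $\mathcal C$ varieties and a K\"ahler criterion, arXiv:2608.20588.

\bibitem[HP24]{HP24} C.~Hacon, M.~P\u{a}un, On the canonical bundle formula and adjunction for generalized Kaehler pairs, arXiv:2404.12007.

\bibitem[Iwa26]{Iwa26} R.~Iwane, Non-nef loci in mixed characteristic, arXiv:2609.02561.

\bibitem[Izu85]{Izu85} S.~Izumi, A measure of integrity for local analytic algebras, \emph{Publ. RIMS} 21 (1985).

\bibitem[Kis78]{Kis78} C.~O.~Kiselman, The partial Legendre transformation for plurisubharmonic functions, \emph{Invent. Math.} 49 (1978).

\bibitem[Kis79]{Kis79} C.~O.~Kiselman, Densit\'e des fonctions plurisousharmoniques, \emph{Bull. Soc. Math. France} 107 (1979).

\bibitem[Kis00]{Kis00} C.~O.~Kiselman, Ensembles de sous-niveau et images inverses des fonctions plurisousharmoniques, \emph{Bull. Sci. Math.} 124 (2000).

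\bibitem[Mum66]{Mum66} D.~Mumford, \emph{Lectures on curves on an algebraic surface}, Princeton Univ. Press, 1966.

\bibitem[OT87]{OT87} T.~Ohsawa, K.~Takegoshi, On the extension of $L^2$ holomorphic functions, \emph{Math. Z.} 195 (1987).

\bibitem[Ric68]{Ric68} R.~Richberg, Stetige streng pseudokonvexe Funktionen, \emph{Math. Ann.} 175 (1968).

\bibitem[Var89]{Var89} J.~Varouchas, K\"ahler spaces and proper open morphisms, \emph{Math. Ann.} 283 (1989).

\bibitem[Vu26]{Vu26} D.-V.~Vu, Big and nef cohomology classes on compact K\"ahler spaces, arXiv:2609.07489.

\bibitem[WN19]{WN19} D.~Witt Nystr\"om, Monotonicity of non-pluripolar Monge--Amp\`ere masses, \emph{Indiana Univ. Math. J.} 68 (2019).

\bibitem[Wu26]{Wu26} L.~Wu, On the local theory of non-archimedean psh functions, arXiv:2609.27610.

\end{thebibliography}

\end{document}
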